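\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\LARGE\bf On the speed and the genealogy of a stable}
\medskip
\centerline{\LARGE\bf branching random walk with selection}
\bigskip\bigskip

{\narrower
\noindent{\it Abstract.} We study a branching random walk in which only the $N$ leftmost particles of each generation reproduce, when the associated random walk is attracted to a stable law of index $\alpha\in(0,2]$ and negativity parameter $\rho\in(0,1)$. Let $v_N$ be the speed of the system. On the time scale $\log N/(\alpha v_N)=(\log N)^{1+\alpha+o(1)}$, we prove that the genealogy converges to the Bolthausen--Sznitman coalescent and that the position converges to an explicit L\'evy process, whatever the initial configuration. We also find the second term of $v_N$. The effective width of the system is $\log N+(1+2\alpha\rho+o(1))\log\log N$, so it depends on the asymmetry of the stable law as well as on its index.
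\par}

\bigskip

\section{Introduction}

Let $\Theta$ be a point process on the real line. In a branching random walk with reproduction law $\Theta$, each particle is replaced after one unit of time by children whose displacements from it form an independent copy of $\Theta$. For a particle $u$ we write $|u|$ for its generation, $V(u)$ for its position and $u_k$ for its ancestor in generation $k$. Unless stated otherwise there is a single ancestor, placed at $0$. We suppose that
\begin{equation}\label{C1}
\E\Big(\sum_{|u|=1}1\Big)>1,\qquad \E\Big(\sum_{|u|=1}e^{-V(u)}\Big)=1.
\end{equation}
The associated random walk $(S_n)$ has step law $\E f(S_1)=\E\sum_{|u|=1}f(V(u))e^{-V(u)}$. The branching random walk is called \emph{stable} if, for some sequence $(a_n)$,
\begin{equation}\label{C2}
S_n/a_n\to\cS_1\ \text{ in law},\qquad \rho:=\P(\cS_1<0)\in(0,1),
\end{equation}
where $(\cS_t)$ is a strictly stable L\'evy process of index $\alpha\in(0,2]$. For $\alpha>1$ this forces $\E S_1=0$, which is the boundary case of Biggins and Kyprianou \cite{BK}.

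The Seneta--Heyde theorem says that $\sum_{|u|=n}e^{-V(u)}$ is asymptotically a deterministic multiple of one random variable, the limit of the derivative martingale or of its stable analogue. It is due to A\"id\'ekon and Shi \cite{AS} when $S_1$ has finite variance and to He, Liu and Zhang \cite{HLZ} in the spectrally positive stable case. Boutaud and Maillard \cite{BM} treat other stable laws. We ask what happens to a stable branching random walk when its population is not allowed to grow.

Start with a set $\cX_0$ of $N$ particles at arbitrary deterministic positions. Let $\cC_n$ be the set of children of $\cX_{n-1}$, and let $\cX_n$ consist of the $N$ leftmost elements of $\cC_n$, with ties broken by a fixed rule. This is the \emph{$N$-branching random walk}. By Kingman's subadditive theorem (see \cite{BG,Mal}), it has a deterministic speed
\[
v_N:=\lim_{n\to\infty}\frac1n\min_{u\in\cX_n}V(u)\qquad\text{a.s. and in }L^1 .
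\]

For light tails, Brunet and Derrida \cite{BD} predicted that $v_N$ is close to the critical speed of a branching random walk confined to a moving interval of length $\log N$. With Mueller and Munier \cite{BDMM1,BDMM2} they refined this length to $\log N+3\log\log N$. They also predicted that on the time scale $\log^3N$ the position has cumulants proportional to $k!\,\zeta(k)$ and the genealogy is the Bolthausen--Sznitman coalescent. In the exactly solvable model where $\Theta$ is Poisson with intensity $e^xdx$, they found the same statistics on the time scale $\log N$; see also \cite{CM}. The first prediction was confirmed using the survival estimates of Gantert, Hu and Shi \cite{GHS}.

\medskip
\noindent{\bf Theorem A} (B\'erard and Gou\'er\'e \cite{BG}). In the boundary case, for binary branching with i.i.d.\ displacements having suitable exponential moments, $v_N\sim\pi^2\E(S_1^2)/(2\log^2N)$.

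\medskip
\noindent{\bf Theorem B} (Mallein \cite{Mal}). For a stable branching random walk satisfying some integrability conditions, $v_N\sim L^*(\log N)/(\log N)^\alpha$ for an explicit slowly varying function $L^*$.

\medskip
The finer predictions have been studied for branching Brownian motion.

\medskip
\noindent{\bf Theorem C} (Berestycki, Berestycki and Schweinsberg \cite{BBS}; Maillard \cite{Mai}). On the time scale $\log^3N$, the genealogy of branching Brownian motion absorbed at a suitable near-critical line converges to the Bolthausen--Sznitman coalescent. On the same scale, the position of $N$-particle branching Brownian motion, started from a specific initial law, converges to a L\'evy process.

\medskip
The proofs of Theorem C use the explicit sine eigenfunctions of Brownian motion in an interval. For $\alpha<2$ there are no such formulas, and a single step may cross the whole population. In this range the critical absorbing barrier was studied by Liu and Zhang \cite{LZ}, but we know of no result on the $N$-branching random walk beyond Theorem B. (When the displacements themselves have polynomial tails, the behaviour is quite different \cite{PRT}.)

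For $x\ge0$, let $R(x)$ be the expected number of strict descending ladder heights of $(S_n)$ in $[-x,0]$, counting $S_0$. Let $V^{(2)}$ be the second smallest position in the first generation, with $V^{(2)}=\infty$ if there are fewer than two children. Besides \eqref{C1} and \eqref{C2}, we assume:
\begin{align}
&\text{(i)}\quad S_1\text{ has a bounded density};\label{A1}\\
&\text{(ii)}\quad \E\Big(\sum_{|u|=|v|=1,\,u\ne v}R(V(u)_+)R(V(v)_+)\,e^{-V(u)-V(v)}\Big)<\infty;\label{A2}\\
&\text{(iii)}\quad \E\big(e^{tV^{(2)}}\big)<\infty\quad\text{for all }t>0.\label{A3}
\end{align}
Since $R(x)\le C(1+x)$, condition (ii) holds if $\sum_{|u|=1}(1+V(u)_+)e^{-V(u)}$ is square integrable. It also holds whenever $\Theta$ is Poisson or consists of a bounded number of i.i.d.\ points.

Two quantities defined without selection enter the results. The first is the survival probability
\[
q_\eps(x):=\P\big(\text{some infinite line of descent satisfies }V(u_k)\le x+\eps k\text{ for all }k\ge0\big).
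\]
The second is the \emph{cutoff speed} $\eps_*(L)$, the least $\eps\ge0$ for which the branching random walk killed outside $[\eps n-L,\eps n]$ is critical. This means that the operator
\[
f\mapsto\E\sum_{|u|=1}(f\1_{[0,L]})(\,\cdot+\eps-V(u))
\]
on $L^2[0,L]$ has spectral radius $1$. We shall see that $\eps_*$ is regularly varying of index $-\alpha$. Let $\gamma$ be Euler's constant, and put
\[
\Lambda_N:=\log N+\log\log N+2\log R(\log N),\qquad T_N:=\frac{\log N}{\alpha v_N},\qquad c_*:=\int_0^\infty R(y)e^{-y}dy .
\]
Our main results are the following.

\begin{theorem}\label{T1}
Assume \eqref{C1}--\eqref{A3}. As $N\to\infty$, we have $T_N=(\log N)^{1+\alpha+o(1)}$, $v_N=\eps_*(\Lambda_N)+O(1/T_N)$, and
\begin{equation}\label{speed1}
v_N=\eps_*(\log N)\Big(1-\big(\alpha(1+2\alpha\rho)+o(1)\big)\frac{\log\log N}{\log N}\Big).
\end{equation}
Moreover,
\begin{equation}\label{speed2}
q_{v_N}(0)\sim\frac{c_*e^{-\gamma}}{N\,T_N}.
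\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Assume \eqref{C1}--\eqref{A3}. Let $m_n:=v_Nn-\max_{u\in\cX_n}V(u)$, and let $n_N$ be integers with $n_Nv_N\to\infty$. Then $(m_{n_N+\lfloor tT_N\rfloor}-m_{n_N})_{t\ge0}$ converges in finite-dimensional distributions to the L\'evy process $(\xi_t)$ with $\E e^{\mathrm i\theta\xi_t}=e^{t\Psi(\theta)}$, where
\[
\Psi(\theta)=-\mathrm i\theta\Big(\gamma+\frac{\Gamma'(1-\mathrm i\theta)}{\Gamma(1-\mathrm i\theta)}\Big).
\]
Thus $\xi_1$ is centred and its $k$-th cumulant is $k!\,\zeta(k)$ for $k\ge2$.
\end{theorem}

In the Bolthausen--Sznitman coalescent \cite{BS}, when there are $j$ blocks, any given $i\ge2$ of them merge at rate $(i-2)!\,(j-i)!/(j-1)!$.

\begin{theorem}\label{T3}
Assume \eqref{C1}--\eqref{A3}, and let $n_N/T_N\to\infty$. Sample $k$ particles uniformly without replacement from $\cX_{n_N}$. Let $\Pi_N(t)$ be the partition of $\{1,\dots,k\}$ that groups them by their ancestors in generation $n_N-\lfloor tT_N\rfloor$. Then $\Pi_N$ converges in finite-dimensional distributions to the Bolthausen--Sznitman coalescent on $\{1,\dots,k\}$.
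\end{theorem}

\noindent{\bf Remarks.} (1) The assumptions hold if $\Theta$ is Poisson with intensity $e^xp(x)dx$, where $p$ is a strictly stable density with $\rho\in(0,1)$ and a heavy right tail. So every time scale $(\log N)^\beta$ with $1<\beta<3$ occurs. These scales fill the gap between the two found in \cite{BDMM2}.

(2) Under the tail conditions of \cite{HLZ} we have $\alpha\rho=1$, and $1+2\alpha\rho=3$ for every $\alpha\in(1,2)$. For binary branching the limit is spectrally negative, and $1+2\alpha\rho=2\alpha-1$. Our concern is $\alpha<2$, but $\alpha=2$ needs no separate treatment. There the formulas agree with \cite{BDMM1,BDMM2}.

(3) Condition \eqref{C2} gives no rate of convergence, so the expansion \eqref{speed1} has to be made around $\eps_*$ and not around a power of $\log N$. Relation \eqref{speed2} locates $v_N$ up to $o(1/T_N)$; see \eqref{vN}. We do not claim that \eqref{A1}--\eqref{A3} are optimal.

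\medskip
The proofs follow one functional of the population: the probability that, if selection stopped now, no line of descent would stay on the left of a given line of slope $\eps$. Its drift comes only from particles near that line or near the selection threshold. A Wiener--Hopf identity (Lemma \ref{WH}) evaluates this drift without any knowledge of eigenfunctions. The required description of the particles near the threshold (Lemma \ref{edge}) is a Seneta--Heyde theorem in a strip.

Several ingredients have a history. Products of this kind are the multiplicative martingales of the functional equation \cite{BK}. Weighting individuals by a survival probability also appears in the work of Hallatschek \cite{Ha}. The link between selection and survival above a line is from \cite{DS,BG}, and the role of a Wiener--Hopf equation at the threshold is from Durrett and Remenik \cite{DR}. The second barrier used to control moments is from \cite{BBS}. From now on \eqref{C1}--\eqref{A3} are in force.

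\section{Stable random walk in a strip}

We write $c,C,\delta$ for positive constants that may change from line to line. They never depend on $N$, $L$, $\eps$ or the positions of the particles.

\medskip
\noindent{\bf The many-to-one formula.} Given a slope $\eps\ge0$, call $H(u):=\eps|u|-V(u)$ the \emph{height} of $u$. Selection keeps the $N$ highest particles. Under $\P_x$ let $X_k:=x+\eps k-S_k$. Then for $f\ge0$,
\begin{equation}\label{m21}
\E\sum_{|u|=n}f\big(x+H(u_1),\dots,x+H(u_n)\big)=e^{\eps n}\,\E_x\big[e^{x-X_n}f(X_1,\dots,X_n)\big].
\end{equation}

\noindent{\bf Renewal functions.} Let $K$ be defined like $R$, with $-S$ in place of $S$. The following facts are classical; see \cite[Chap.~XII]{Fe} and \cite{BeD,CC}. On $[0,\infty)$ both functions are continuous, nondecreasing and subadditive, with $R(0)=K(0)=1$. In particular $R(x+y)\le C(1+y)R(x)$, and likewise for $K$. They are regularly varying, of indices $\alpha\rho$ and $\alpha(1-\rho)$ respectively. For $x\ge0$,
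\begin{equation}\label{harm}
R(x)=\E[R(x+S_1);\,x+S_1\ge0],\qquad K(x)=\E[K(x-S_1);\,x-S_1\ge0].
\end{equation}
We use \eqref{harm} to \emph{define} $R(x)$ and $K(x)$ for $x<0$.

\begin{lemma}\label{WH}
The functions $R$ and $K$ are continuous on $\R$, and for $t\ge0$,
\[
\int_0^tK(t-s)R(-s)\,ds=\int_0^tR(t-s)K(-s)\,ds=t.
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the first ascending ladder height of $S$, whose renewal function is $K$. By duality, $\sum_{n\ge0}\P(\max_{k\le n}S_k\le0,\,-S_n\in dy)=R(dy)$. Hence, for $s\ge0$,
\[
\P(\mathcal H>s)=\int_{[0,\infty)}\P(S_1>s+y)\,R(dy)=R(-s),
\]
which gives continuity. With $h=\E e^{-\theta\mathcal H}$, the Laplace transforms of $K(s)$ and $R(-s)$ are $1/(\theta(1-h))$ and $(1-h)/\theta$. Their product is $\theta^{-2}$, so the first integral equals $t$. Replacing $S$ by $-S$ gives the rest.
\end{proof}

We may take $(a_n)$ nondecreasing with $a_0=1$. Let $\tau=\tau(L):=\min\{n\ge1:a_n\ge L\}$, which is regularly varying of index $\alpha$. Besides the invariance principle for $S$, we use two limit theorems.

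\begin{itemize}
\item \emph{Local limit theorem} \cite[Theorem 4.3.1]{IL}. The density of $S_n/a_n$ converges uniformly to that of $\cS_1$, which is continuous and positive on $\R$.
\item \emph{Conditioned invariance principle} \cite[Theorem 1.1]{CC}. For $x\ge0$, let $\P_x^\uparrow$ have density $R(x+S_n)\1_{\{x+S_k\ge0,\,k\le n\}}/R(x)$ up to time $n$. If $L\to\infty$ and $x=o(L)$, then under $\P_x^\uparrow$ the process $(x+S_{\lfloor t\tau\rfloor})/L$ converges in the Skorokhod space to $\cS^\uparrow$, the stable process started at $0$ and conditioned to stay positive.
\end{itemize}
Also $S_n\to\infty$ $\P^\uparrow_x$-a.s.\ \cite{BeD}. The same statements hold for $-S$ and $K$.

By \eqref{harm} and the Harris inequality, $R(x)\ge R(a_n)\P(S_n\ge a_n)\P(\min_{k\le n}S_k\ge-x)$. So, for $x\ge0$,
\begin{equation}\label{pers}
\P\Big(\min_{k\le n}S_k\ge-x\Big)\le C\frac{R(x)}{R(a_n)},\qquad \P\Big(\max_{k\le n}S_k\le x\Big)\le C\frac{K(x)}{K(a_n)}.
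\end{equation}
Splitting a path at its minimum gives $1=\sum_{k=0}^n\P(\max_{j\le k}S_j\le0)\P(\min_{j\le n-k}S_j\ge0)$. The sequences $R(a_n)$ and $K(a_n)$ are regularly varying of indices $\rho$ and $1-\rho$, so \eqref{pers} yields
\begin{equation}\label{tauRK}
\tau(L)\le CR(L)K(L).
\end{equation}

For $x,y\in\R$ and $n\ge1$, define
\[
Q_n(x,y)\,dy:=e^{\eps n}\,\P_x\big(X_1,\dots,X_{n-1}\in[0,L],\ X_n\in dy\big),\qquad Q_nf(x):=\int_0^LQ_n(x,y)f(y)\,dy,
\]
taking the version given by the iterated integral of the step density. The endpoints $x,y$ are not required to lie in $[0,L]$. Read backwards, the path is that of $\hat X_k:=y-\eps k+S_k$, and $Q_n(x,y)=Q_n(L-y,L-x)$. Put
\[
w_n(x):=\min\Big\{1,\frac{K(x_+)}{K(a_n)},\frac{R((L-x)_+)}{R(a_n)}\Big\},\qquad w:=w_\tau .
\]
On $[0,L]$ we have $w(x)\asymp K(x)R(L-x)/(K(L)R(L))$.

\begin{lemma}\label{upper}
Let $\eps n\le M$. With constants depending on $M$, the following hold.

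{\rm(i)} $Q_n1(x)\le Cw_n(x)$ and $Q_n(x,y)\le Ca_n^{-1}w_n(x)w_n(L-y)$.

{\rm(ii)} The probability that $X$ reaches $[L/2,\infty)$ by time $n$, without first being negative at a positive time, is at most $CK(x_+)/K(L)$. For $\hat X$ it is at most $CR(y_+)/R(L)$.

{\rm(iii)} For $x\le L$, $\ \E_x\sum_{k=0}^ne^{(X_k-L)/2}\1_{\{X_1,\dots,X_k\le L\}}\le C$.
\end{lemma}

\begin{proof}
The drift moves the path by at most $M$, so it can be removed at the cost of shifting the barriers by $M$. The first bound in (i) is then \eqref{pers}. For the second, cut the path into three nearly equal parts. Apply \eqref{pers} to the first part and to the reversed third part, and bound the density of the middle part by $C/a_n$. Statement (ii) follows from \eqref{harm} and optional stopping. For (iii) let $z=L-x$. Splitting $S$ at its minimum bounds the expectation by
\[
C\int_{[0,z]}R(ds)\int_{[0,\infty)}K(dt)\,e^{-(z-s+t)/2}.
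\]
This is bounded, because $R$ and $K$ give bounded mass to unit intervals.
\end{proof}

\begin{lemma}\label{limits}
Let $L\to\infty$ with $\eps\tau=O(1)$.

{\rm(i)} The process $-\cS$ killed outside $(0,1)$ has a transition density $J_t(r,r')$ which is continuous on $(0,\infty)\times\R^2$, positive for $r,r'\in(0,1)$ and zero otherwise. If $n/\tau\to t>0$, then
\[
\sup_{x,y\in\R}\big|Le^{-\eps n}Q_n(x,y)-J_t(x/L,y/L)\big|\to0 .
\]

{\rm(ii)} $Q_\tau\1_{[L/4,3L/4]}(x)\ge cw(x)$ for $0\le x\le L-\eps\tau$.

{\rm(iii)} There are nonzero finite measures $\nu,\hat\nu$ on $(0,1)$ such that, for $n\sim\tau$, $f\in C[0,1]$ and fixed $x,y\in\R$,
\begin{align*}
K(L)e^{-\eps n}\int_0^LQ_n(x,z)f(z/L)\,dz&\to K(x)\,\nu(f),\\
R(L)e^{-\eps n}\int_0^Lf(z/L)Q_n(z,y)\,dz&\to R(y)\,\hat\nu(f).
\end{align*}
\end{lemma}

\begin{proof}
(i) Let $x/L\to r$ and $y/L\to r'$ in $[-\infty,\infty]$. Unless $r,r'\in(0,1)$, Lemma \ref{upper}(i) gives $LQ_n(x,y)\to0$. If $r,r'\in(0,1)$, suspend the killing during the middle $\lfloor\eta n\rfloor$ steps. The modified kernel, multiplied by $Le^{-\eps n}$, converges to a limit depending only on $(t,r,r',\eta)$. This follows from the invariance principle for the first part and the reversed last part, and the local limit theorem for the middle part.

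The error made in $LQ_n(x,y)$ is at most a constant times the probability that $X$ first exits during the middle part. The exit time of the stable process has no atoms, so this error vanishes as $L\to\infty$ and then $\eta\to0$. Thus $Le^{-\eps n}Q_n(x,y)$ has a limit $J_t(r,r')$ along every such sequence. It follows that $J$ is continuous and that the convergence is uniform. The invariance principle identifies $J$, and the Chapman--Kolmogorov equation passes to the limit.

For positivity, let $r,r'\in[\eta,1-\eta]$ with $|r-r'|\le s^{1/\alpha}$. An exit occurs in one of the two halves of the path, so
\[
J_s(r,r')\ge cs^{-1/\alpha}-Cs^{-1/\alpha}\,\P\Big(\sup_{s'\le s}|\cS_{s'}|\ge\eta\Big)>0
\]
for small $s$. Hence $J_t(r,r)>0$ for all $t$. If $\alpha>1$, a chain of $t/s$ such steps joins any two points of $[\eta,1-\eta]$. If $\alpha\le1$, then $\cS$ has jumps of both signs. A single jump takes the killed process from $r$ to any neighbourhood of $r'$ in a short time with positive probability, and $J$ is positive near $(t,r',r')$.

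(ii) It suffices to consider sequences with $x/L\to r\in[0,1]$. For $r\in(0,1)$ use (i). For $r=0$, consider the event that $x-S_k$ stays in $[0,L/2]$ up to time $\tau$ and ends above $L/4$. Its probability is at least $K(x)/K(L)$ times its probability for the conditioned walk. The latter is bounded below, by the conditioned invariance principle and the positivity in (i). For $r=1$, argue in the same way with the walk $L-x-\eps\tau+S_k$.

(iii) We treat the second limit; the first is identical. By Lemma \ref{upper}(i), the range $z\le\eta L$ contributes $O(\eta)$, so we may assume that $f$ vanishes near $0$. First let $\eps=0$. For $y\ge0$, the conditioned invariance principle gives the claim with
\[
\hat\nu(f)=\E\Big[f(\cS_1^\uparrow)(\cS_1^\uparrow)^{-\alpha\rho};\ \sup_{t\le1}\cS_t^\uparrow<1\Big].
\]
This measure is finite by Lemma \ref{upper}(i), and nonzero as in (ii). For $y<0$, condition on the first step and use \eqref{harm}, with \eqref{pers} for domination.

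A drift of total size $O(1)$ can affect only the constraint at $0$. Fix $A>|y|+\eps n$. Consider the paths that end above $cL$ and satisfy exactly one of the two constraints at $0$, with and without drift. Their probability is at most
\[
\frac{C}{R(L)}\,\P^\uparrow_{y+A}\big(|y+S_k|\le\min(\eps k,A)\text{ for some }k\ge1\big).
\]
This is $o(1/R(L))$, since $\eps\to0$ and, $\P^\uparrow_{y+A}$-a.s., $S_k\to\infty$ and $y+S_k\ne0$ for $k\ge1$.
\end{proof}

Jentzsch's theorem \cite[V.6.6]{Sch} states that a compact integral operator with an almost everywhere positive kernel has a simple positive eigenvalue, with a positive eigenfunction, which exceeds the modulus of every other eigenvalue. Applied to $J$, it gives $\lambda>0$ and continuous functions $\varphi,\hat\varphi$ on $\R$, positive on $(0,1)$ and zero elsewhere, such that $\max\varphi=1$ and
\begin{equation}\label{jen}
\sup_{r,r'}\big|e^{\lambda t}J_t(r,r')-\varphi(r)\hat\varphi(r')\big|\to0,\qquad t\to\infty .
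\end{equation}
The convergence is uniform because $J_1$ is bounded. Put $\kappa:=e^\lambda\nu(\varphi)$ and $\hat\kappa:=e^\lambda\hat\nu(\hat\varphi)$.

\begin{lemma}\label{eigen}
Let $L\to\infty$ with $\eps\tau=O(1)$. Let $f=f_L:[0,L]\to[0,1]$ satisfy $\sup f=1$ and $\sup_{[0,L]}|f-Q_\tau f|\to0$. Then $\eps\tau\to\lambda$, and $f(Lr)\to\varphi(r)$ uniformly on $[0,1]$. Moreover $Q_\tau f\ge cw$ on $[0,L-\eps\tau]$, and $K(L)Q_\tau f(x)\to\kappa K(x)$ for each $x\in\R$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\eps\tau\to\lambda'$. By Lemma \ref{limits}(i),
\[
f(Lr)=e^{\lambda'}\int_0^1J_1(r,r')f(Lr')\,dr'+o(1)
\]
uniformly. So a further subsequence converges uniformly to a nonnegative eigenfunction of $J_1$ with maximum $1$ and eigenvalue $e^{-\lambda'}$. By \eqref{jen} it is $\varphi$, and $\lambda'=\lambda$. The rest follows from Lemma \ref{limits}(ii) and (iii).
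\end{proof}

By \eqref{m21}, the operator defining $\eps_*(L)$ is conjugate to $Q_1$. The spectral radius is continuous on compact operators. Hence that of $Q_1$ is continuous in $\eps$, and by Lemma \ref{limits}(i) that of $Q_\tau=Q_1^\tau$ tends to $e^{\lambda'-\lambda}$ when $\eps\tau\to\lambda'$. So $\eps_*(L)$ exists for large $L$, and
\begin{equation}\label{cut}
\eps_*(L)\sim\lambda/\tau(L).
\end{equation}

\section{Survival above a line}

Let $\eps>0$ and $q=q_\eps$. Thus $q(x)$ is the probability that a particle of height $x$ has a line of descent whose heights are all nonnegative. Put
\begin{equation}\label{qbar}
\bar q(x):=1-\E\prod_{|u|=1}\big(1-q(x+H(u))\big),\qquad x\in\R .
\end{equation}
Both functions are nondecreasing, and $q=\bar q\1_{[0,\infty)}$. Since there is a child with $V\le-c$ with positive probability,
\begin{equation}\label{harnack}
q(x)\ge c\,q(x+c),\qquad x\ge0 .
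\end{equation}

The mean number of particles of generation $n$ with $H\ge0$ is $\E[e^{S_n};S_n\le\eps n]$. It tends to infinity, as one sees by applying the local limit theorem near $\log^2n$. An embedded supercritical Galton--Watson process therefore shows that $q(x)>0$ for large $x$, and then $q(0)>0$ by \eqref{harnack}. On the other hand $\min_{|u|=n}V(u)\to\infty$ a.s.\ \cite[Theorem 3]{Bi}, so $q_\eps(x)\to0$ as $\eps\to0$ for each $x$.

We define $L=L(\eps)$ as the largest solution of
\[
e^{-L}R(L)=\sup_{x\ge0}e^{-x}q(x).
\]
Then $L(\eps)$ is nonincreasing and tends to infinity as $\eps\to0$.

\begin{proposition}\label{wave}
As $\eps\to0$, we have $\eps\tau(L)\to\lambda$ and
\begin{align}
&q(x)\asymp e^{x-L}R(L)w(x)\asymp e^{x-L}\frac{K(x)R(L-x)}{K(L)}\qquad\text{on }[0,L],\label{q1}\\
&q(x)=e^{x-L}R(L)\big(\varphi(x/L)+o(1)\big)\qquad\text{uniformly on }\R,\label{q2}\\
&q(0)\sim\kappa e^{-L}R(L)/K(L),\qquad \bar q(x)/q(0)\to e^xK(x)\quad\text{locally uniformly},\label{q3}\\
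&\bar q(x)\le Cq(0)e^xK(x_+)\qquad\text{on }\R.\label{q4}
\end{align}
\end{proposition}

\begin{proof}
We first show that $\eps\tau(L)$ is bounded. Suppose that it tends to infinity along a sequence. Fix a large $A$ and choose $L'$ with $\eps\tau(L')\to A$. Then $L'\to\infty$ and $L'=o(L)$. In this paragraph $Q$ refers to the strip $[0,L']$. Let $\mu=\sup_{[0,L']}e^{-x}q(x)\le e^{-L}R(L)$, and let $f(x)=e^{-x}q(x)/\mu$ on $[0,L']$. Keep in \eqref{qbar} only the children landing in $[0,L']$. Bonferroni's inequality and \eqref{A2} give $f\ge Q_1f-C\mu e^{L'}$. By \eqref{harnack}, $f\ge e^{-CL'}$. Hence $Q_1f\le(1+e^{-L/2})f$, and so $Q_{\tau(L')}f\le2f$. But on $I=[L'/3,2L'/3]$, Lemma \ref{limits}(i) gives $Q_{\tau(L')}f\ge ce^A\inf_If$, with $c$ independent of $A$. This is a contradiction for large $A$.

Now put $g(x)=e^{L-x}\bar q(x)$. Then $g\le1$ on $[L,\infty)$ and $\sup_{[0,L]}g=R(L)$. By \eqref{qbar} and \eqref{m21},
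\begin{equation}\label{geq}
g(x)=\int_0^\infty Q_1(x,y)g(y)\,dy-r(x),
\end{equation}
where
\[
0\le r(x)\le e^{L-x}\,\E\sum_{u\ne v}q(x+H(u))\,q(x+H(v)),
\]
the sum being over the first generation. Let $\sigma=\min\{k\ge1:X_k\notin[0,L]\}$. Iteration gives, for $x\le L$,
\begin{equation}\label{duh}
g(x)=Q_\tau g(x)+\E_x\big[e^{\eps\sigma}g(X_\sigma);\,\sigma\le\tau,\,X_\sigma>L\big]-\E_x\sum_{k<\sigma\wedge\tau}e^{\eps k}r(X_k).
\end{equation}
By Lemma \ref{upper}, the first term is at most $CR(L)w(x)$ and the second is at most $CK(x_+)/K(L)$. So
\begin{equation}\label{gup}
g(x)\le CR(L)w(x),\qquad x\le L .
\end{equation}
In particular $q(y)\le Ce^{y-L}R((L-y)_+)$ for all $y$. Subadditivity and \eqref{A2} now give
\begin{equation}\label{rup}
r(x)\le Ce^{x-L}R(L-x)^2\le Ce^{(x-L)/2},\qquad x\le L .
\end{equation}

In the last term of \eqref{duh}, the times with $X_k<L/2$ contribute at most $C\tau e^{-L/4}$. The other times contribute at most $CK(x_+)/K(L)$, by Lemma \ref{upper}(ii), (iii) and the strong Markov property. Therefore
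\begin{equation}\label{almost}
|g(x)-Q_\tau g(x)|\le CK(x_+)/K(L),\qquad x\le L .
\end{equation}
So Lemma \ref{eigen} applies to $g/R(L)$. It gives $\eps\tau\to\lambda$ and \eqref{q2}. Together with \eqref{almost} it also gives \eqref{q3}, where local uniformity comes from monotonicity. The bound \eqref{q4} follows from \eqref{gup} for $x\le L$, and from $\bar q\le1$ for $x>L$.

Finally, for $0\le x\le L-\eps\tau$, Lemma \ref{eigen} and \eqref{almost} give
\[
g(x)\ge(cR(L-x)-C)K(x)/K(L).
\]
This proves the lower bound in \eqref{q1} when $L-x$ exceeds a constant. Monotonicity of $q$ covers the remaining $x$.
\end{proof}

\begin{proposition}\label{width}
As $D\to\infty$, we have $L(\eps_*(D))=D+O(1)$. In particular $q_{\eps_*(D)}(0)\asymp e^{-D}R(D)/K(D)$.
\end{proposition}

\begin{proof}
Let $\eps=\eps_*(D)$ and $L=L(\eps)$. By \eqref{cut} and Proposition \ref{wave}, $L\sim D$. By the Krein--Rutman theorem there is a bounded function $\psi\ge0$ with $\psi(x)=\int_0^DQ_1(x,y)\psi(y)\,dy$ for all $x\in\R$. Normalise it by $\sup_{[0,D]}\psi=K(D)$. Lemmas \ref{upper} and \ref{eigen}, for the strip $[0,D]$, show that
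\[
\psi(x)\le CK(x_+),\qquad \psi\ge c\ \text{ on }[0,D/2],\qquad \psi\to\kappa K\ \text{ pointwise}.
\]
By time reversal, $\int_0^D\psi(D-x)Q_1(x,y)\,dx=\psi(D-y)$ for all $y$. Integrating \eqref{geq} against $\psi(D-x)$ over $[0,D]$ therefore gives
\[
\int_0^D\psi(D-x)\,r(x)\,dx=\int_D^\infty\psi(D-y)\,g(y)\,dy .
\]

Suppose that $L-D\to\infty$ along a sequence. The left side tends to $0$ by \eqref{rup}. The right side is bounded below by Fatou's lemma, since $g\ge c$ on $[D,D+1]$ by \eqref{q1}.

Suppose instead that $D-L\to\infty$. The right side is at most $Ce^{L-D}\to0$. Choose $A\ge0$ with $\P(V^{(2)}\le A)>0$. If $Z$ is the number of children that start a surviving line, then
\[
r(x)=e^{L-x}\,\E(Z-1)_+\ge e^{L-x}\,\P(V^{(2)}\le A)\,q(x-A)^2 .
\]
Since $q(L)\ge c$, we get $r\ge c$ on $[L+A,L+A+1]$, so the left side is bounded below. Both cases are thus impossible.
\end{proof}

\section{The survival functional and a priori bounds}

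From now on $N\to\infty$, and the slope $\eps=\eps_N\to0$ is \emph{admissible}, meaning that $L=L(\eps)=\Lambda_N+O(1)$. By Proposition \ref{width}, $\eps_*(\Lambda_N+O(1))$ is admissible. Put
\begin{equation}\label{Tb}
T=T(L):=\frac{LR(L)K(L)}{\kappa\hat\kappa},\qquad b:=\log\frac{c_*}{NTq(0)},\qquad \ell:=\log^2L .
\end{equation}
By \eqref{q3}, $b=L-\Lambda_N+\log(c_*\hat\kappa)+o(1)$, so $b$ is bounded. Using also \eqref{tauRK}, we have
\begin{equation}\label{scales}
N\asymp\frac{e^L}{LR(L)^2},\qquad Nq(0)\asymp\frac1T,\qquad cL\tau\le T\le L^4,\qquad \tau Ne^{-L}\le\frac{C}{R(L)} .
\end{equation}

We regard $\cX_n$ as a subset of the branching random walk without selection started from $\cX_0$, whose filtration is $(\cF_n)$. Let $m_n:=\min_{u\in\cX_n}H(u)$. The \emph{survival functional} is
\[
F_n(a):=\prod_{u\in\cX_n}\big(1-q(H(u)-a)\big),\qquad a\in\R .
\]
By the next lemma it is a distribution function with finite mean. We set
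\[
B_n:=\int a\,dF_n(a)-\gamma,\qquad Y_n:=\sum_{u\in\cX_n}e^{H(u)-B_n-L}.
\]
Most of the time the population occupies the strip $[B_n,B_n+L]$, up to small corrections. All estimates below are uniform in $\cX_0$.

\begin{lemma}\label{tails}
{\rm(i)} For every $A>0$ and every $\eps>0$, admissible or not, $F_n(a)\le1-c$ implies $F_n(a-y)\le C_Ae^{-Ay}$ for all $y\ge0$.

{\rm(ii)} For $y\ge0$,
\[
F_n(B_n-y)\le C_Ae^{-Ay},\qquad 1-F_n(B_n+y)\le\sum_{u\in\cX_n}q(H(u)-B_n-y)\le Ce^{-y/2}.
\]
Moreover $B_n\le\max_{u\in\cX_n}H(u)\le B_n+L+C$ and $m_n\le B_n+\log T+C$.
\end{lemma}

\begin{proof}
(i) Let $y\ge2$, and choose $k$ with $y^2\le2^k<2y^2$. In a branching random walk from one ancestor, let $Z$ count the particles $u$ of generation $k$ with $\max_{j\le k}V(u_j)\le y$. Following the two leftmost children of each particle, we get from \eqref{A3}
\[
\P(Z<2^k)\le2^k\big(\E e^{(A+1)V^{(2)}_+}\big)^ke^{-(A+1)y}\le C_Ae^{-Ay}.
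\]
For every $x$ we have $1-q(x+y)\le\E[(1-q(x))^Z]$. Nonincreasing functions of $Z$ are positively correlated, so
\[
F_n(a-y)\le\E[t^Z]\big|_{t=F_n(a)}\le\P(Z<2^k)+(1-c)^{y^2}.
\]

(ii) Let $a_0$ be a median of $F_n$. Part (i) bounds the lower tail about $a_0$. Applied to one particle, with $q(L)\ge c$, it also gives $q(L+C)>1/2$. Hence $\max H\le a_0+L+C$. By \eqref{q1}, $q(x-y)\le Ce^{-y/2}q(x)$ for $x\le L+C$. Also
\[
\sum_uq(H(u)-a_0-1)\le-\log F_n(a_0+1)\le\log2 .
\]
This bounds the upper tail about $a_0+1$, and so $|B_n-a_0|\le C$. We may replace $a_0+1$ by $B_n$ in the sum, because $q(x+1)\le C(q(x)+q(0))$ and $Nq(0)\le C$.

The inequality $B_n\le\max H$ holds because $F_n=1$ above $\max H$. Lastly, $Nq(m_n-B_n)\le C$, while $q(x)\ge cq(0)e^x$ on $[0,L/2]$. This gives the bound on $m_n$.
\end{proof}

To follow ancestry we use colours. In some generation $n_0$, each particle of $\cX_{n_0}$ receives a colour from a fixed finite set, and colours are inherited afterwards. Any independent randomness used for this is added to $\cF_{n_0}$. Given a fixed vector $s=(s_i)$ indexed by the colours, put $H^s(u)=H(u)+s_i$ when $u$ has colour $i$. For $n\ge n_0$, define $F_n^s$ and $B_n^s$ with $H^s$ in place of $H$. With $|s|=\max_i|s_i|$, we have $F_n(a-|s|)\le F_n^s(a)\le F_n(a+|s|)$.

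By \eqref{qbar}, the product of $1-q(H^s(v)-a)$ over all $v\in\cC_{n+1}$ has conditional mean $\prod_{u\in\cX_n}(1-\bar q(H^s(u)-a))$. This gives the exact identity
\begin{equation}\label{basic}
\E[F^s_{n+1}(a)\mid\cF_n]-F_n^s(a)=\E[\cL_{n+1}(a)\mid\cF_n]-\cG_n(a),
\end{equation}
where
\begin{align*}
\cL_n(a)&:=F_n^s(a)\Big(1-\prod_{v\in\cC_n\setminus\cX_n}\big(1-q(H^s(v)-a)\big)\Big),\\
\cG_n(a)&:=F_n^s(a)\Big(1-\prod_{u\in\cX_n:\,H^s(u)<a}\big(1-\bar q(H^s(u)-a)\big)\Big).
\end{align*}
The term $\cL_n$ accounts for particles removed by selection above the level $a$, and $\cG_n$ for particles kept below it. By \eqref{q4},
\begin{equation}\label{gain}
T\cG_n(a)\le CF_n^s(a)\,\frac1N\sum_{u\in\cX_n}e^{H^s(u)-a}\1_{\{H^s(u)<a\}},\qquad T\int\cG_n(a)\,da\le C .
\end{equation}
The aim of this section is to control $\cL_n$ as well. Put
\[
I_n:=T\int(1+e^{B_n-a})\,\cL_n(a)\,da .
\]

\begin{proposition}\label{apriori}
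{\rm(i)} Fix $M$. For large $N$, all $n\ge\max(\tau,n_0)$ and all $k\le M\tau$,
\[
\E\int\big|\E[F^s_{n+k}(a)\mid\cF_n]-F_n^s(a)\big|\,da\le L^{-1/2}.
\]

{\rm(ii)} Uniformly in $n\ge2\tau$, the variables $R(L)Y_n$ are tight, and $I_n$ is at most the sum of a variable with bounded moment of order $4/3$ and a nonnegative variable with mean $o(1)$.
\end{proposition}

The proof uses three lemmas. The first shows that $B_n$ cannot retreat far in $\tau$ generations.

\begin{lemma}\label{retreat}
There is $d_L=o(\log L)$ such that $\P(B_\tau<B_0-d_L)\le L^{-5}$.
\end{lemma}

\begin{proof}
Assume $B_0=0$. We compare with a narrower strip, for which selection is almost harmless. Let $\eps'=\eps_*(L-\log T-2\log\log L)$, and define $q',H',F'_n$ with $\eps'$ in place of $\eps$. Up to time $\tau$ we have $|H'-H|\le C$. By Proposition \ref{width},
\[
h:=L-L(\eps')=\log T+2\log\log L+O(1),\qquad Nq'(0)\asymp\log^2L .
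\]
If selection removes a particle with $H'\ge a$ in generation $n$, then $F_n'(a)\le(1-q'(0))^N$. So \eqref{basic}, applied with $\eps'$, gives
\begin{equation}\label{narrow}
\E F'_\tau(a)\le F_0'(a)+\tau e^{-c\log^2L}.
\end{equation}
Let $j=5\log\log L$. By \eqref{q1},
\begin{equation}\label{compare}
q'(x-h)\le Cq(x)\quad(x\in\R),\qquad q'(x-h+j)\ge cq(x)\quad(x\ge h-j).
\end{equation}
In the second bound, the shifts in $K$ and $R$ cost at most a factor $Chj$, which is less than $e^j$.

By Lemma \ref{tails}, $\sum_{u\in\cX_0}q(H(u)+C)\ge1/2$. The terms with $H(u)+C<h-j$ contribute at most $Nq(h-j)\le Che^{h-j}/T\to0$. So \eqref{compare} gives $F_0'(h-j-C)\le1-c$. Take $a=h-j-C-y$ with $y\ge0$. By Lemma \ref{tails}(i) and \eqref{narrow},
\[
\P(F'_\tau(a)>1/2)\le C_Ae^{-Ay}+2\tau e^{-c\log^2L}.
\]
On the complementary event, \eqref{compare} gives $\sum_{u\in\cX_\tau}q(H(u)+C-a+h)\ge c$. Lemma \ref{tails}(ii) then gives $B_\tau\ge-j-y-C$. Take $y=6A^{-1}\log L$, and let $A\to\infty$ slowly.
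\end{proof}

\begin{lemma}\label{var}
Start one particle at height $x\le L-\ell$, and let $n\le M\tau$. Let $D_1,\dots,D_n$ be intervals contained in $(-\infty,L-\ell]$, with $D_n\subset[z,\infty)$. Let $Z$ be the number of particles $u$ of generation $n$ with $H(u_k)\in D_k$ for $1\le k\le n$. Then $\operatorname{Var}Z\le C_Mn\,e^{x-2z+L-\ell}$.
\end{lemma}

\begin{proof}
By \eqref{m21}, a particle of height $y$ in generation $k$ contributes to $Z$ a mean amount $h_k(y)\le Ce^{y-z}\1_{\{y\le L-\ell\}}$. Now $Z-\E Z$ is a sum of orthogonal terms, one for each particle $u$ with $|u|<n$ that has met the constraints so far. The term of $u$ is the centred sum of $h_{|u|+1}$ over its children. If $H(u)=y$, then by \eqref{C1} and \eqref{A2} its conditional variance is at most
\[
Ce^{-2z}(e^{L-\ell}e^y+e^{2y})\le Ce^{y-2z+L-\ell}.
\]
It remains to sum over $u$, using $\E\sum_{|u|=k}e^{H(u)}\le Ce^x$.
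\end{proof}

Let $\cN_n(z):=\#\{v\in\cC_n:H(v)\ge z\}$.

\begin{lemma}\label{count}
Assume $B_0=0$.

{\rm(i)} $\P(R(L)Y_\tau e^{B_\tau}>A)\le CA^{-1/2}$ for $A\ge1$.

{\rm(ii)} There are an event $E$ with $\P(E^c)\le Ce^{-\ell}$ and variables $\Xi(z)\ge0$ such that, for all $z\in\R$,
\[
\cN_\tau(z)\le CNe^{-z}(1+z_+)(1+\Xi(z))\ \text{ on }E,\qquad \E[\Xi(z);E]\le C\ell^2\big(Y_0\wedge1+L^{-\delta}\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{tails} and \eqref{q1},
\begin{equation}\label{init}
\sum_{u\in\cX_0}e^{H(u)}w(H(u))\le\frac{Ce^L}{R(L)},\qquad \sum_{u\in\cX_0}e^{H(u)}\frac{K(H(u)_+)}{K(L)}\le Ce^L(Y_0\wedge1).
\end{equation}
Call \emph{sources} the particles of $\cX_0$ and the particles of $\cX_1,\dots,\cX_{\tau-1}$ with negative height. In each generation $k\ge1$, the sum of $e^H$ over the sources is at most $N$. We trace each particle back to the last source among its strict ancestors. The heights in between are nonnegative.

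Let $E_t$ be the event that no particle of $\cX_0,\cC_1,\dots,\cC_\tau$ is higher than $L+t$. By \eqref{m21}, Lemma \ref{upper}(ii), \eqref{init} and \eqref{scales}, we have $\P(E_t^c)\le Ce^{-t}$.

(i) Lemma \ref{upper}(i) for the strip $[0,L+t]$ gives
\[
\E\Big[\sum_{u\in\cX_\tau}e^{H(u)-L};E_t\Big]\le C(1+t)\sum_{u\in\cX_0}e^{H(u)-L}w(H(u))+C\tau Ne^{-L}\le\frac{C(1+t)}{R(L)} .
\]
Take $t=\log A$ and use Markov's inequality.

(ii) Take $E=E_\ell$. On $E$ we have $\cN_\tau(z)\le Z'+Z''$. Here $Z'$ and $Z''$ count, without regard to selection, the paths that go from a source to a height at least $z$ in generation $\tau$, are nonnegative at intermediate times and never exceed $L+\ell$. Such a path is counted in $Z''$ if it visits $(L-\ell,L+\ell]$, endpoints included, and in $Z'$ otherwise.

By Lemma \ref{upper}(i), \eqref{init} and \eqref{scales},
\begin{equation}\label{plain}
\sum_{u\in\cX_0}e^{H(u)}Q_\tau(H(u),y)\le CNR(y_+),\qquad \sup_{x<0}Q_j(x,y)\le\frac{CR(y_+)}{a_jK(a_j)R(a_j)}\le\frac{CR(y_+)}{j^{4/3}} .
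\end{equation}
Multiply by $e^{-y}$ and integrate over $y\ge z$. We find that the conditional means of the contributions of the sources to $Z'$ add up to at most $CNe^{-z}(1+z_+)$.

No particle reproduces on behalf of two sources, so the terms in the proof of Lemma \ref{var} remain orthogonal across sources. The sum of $e^H$ over all sources is at most $CLe^L$. Hence $Z'$ differs from the sum of the conditional means by a variable whose second moment is at most $L^Ce^{2L-\ell-2z}\le N^2e^{-2z-\ell/2}$.

For $Z''$, let $Q''_j(x,y)$ be the part of the kernel of the strip $[0,L+\ell]$ that comes from paths visiting $(L-\ell,L+\ell]$. If there is a visit by time $j/2$, stop $X$ at the first visit. Otherwise stop $\hat X$ at its first visit. Lemma \ref{upper}(i) and (ii) give
\[
Q_j''(x,y)\le C\ell^2R(y_+)\Big(\frac{K(x_+)}{K(L)\,a_jR(a_j)^2}+\frac{w_j(x)}{R(L)\,a_jK(a_j)}\Big).
\]
With $j=\tau$, \eqref{init} yields
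\[
\sum_{u\in\cX_0}e^{H(u)}Q''_\tau(H(u),y)\le C\ell^2NR(y_+)\big(Y_0\wedge1+1/K(L)\big).
\]
For the later sources, choose $\delta'>0$ with $R(L),K(L)\ge L^{2\delta'}$. Use the bound on $Q_j''$ for $j\le L^{\delta'}$. For larger $j$ use the second bound in \eqref{plain}, which holds for any width. This gives $\sum_j\sup_{x<0}Q_j''(x,y)\le C\ell^2L^{-\delta'/3}R(y_+)$. Therefore
\[
\E Z''\le C\ell^2Ne^{-z}(1+z_+)(Y_0\wedge1+L^{-\delta}),
\]
and (ii) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Let $n\ge\tau$. Translate so that $B_{n-\tau}=0$, and apply Lemmas \ref{retreat} and \ref{count} from generation $n-\tau$. Put $d=(B_{n-\tau}-B_n)_+$. Lemma \ref{retreat} and Lemma \ref{count}(i), with $A=R(L)^{1/2}$, give
\begin{equation}\label{Ysmall}
\E[Y_n\wedge1]\le L^{-\delta},\qquad n\ge\tau .
\end{equation}

If $m_n\ge z$, then $\cN_n(z)\ge N$. Hence $\P(E,m_n\ge\ell)\le C\ell^3e^{-\ell}$, and $\P(E,m_n\ge z_0)\le\E[\Xi(z_0);E]$ for a large constant $z_0$. In particular, $E'=E\cap\{d\le d_L,\,m_n<\ell\}$ has probability at least $1-2L^{-5}$.

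By Lemma \ref{tails}, $(1+e^{B_n-a})F_n^s(a)\le C\min(1,e^{3(a-B_n)})$. Since $\cL_n(a)=0$ for $a>m_n+|s|$, we always have $I_n\le CT\log L$. So $\E[I_n;E'^c]\to0$. Also, by \eqref{q4}, a removed particle of height $x$ contributes to $I_n$ at most
\[
CT\int\min(1,e^{3(a+d)})\,q(x+|s|-a)\,da\le\frac CNe^{3d/2}e^x\min(1+x_+,e^{x/2}).
\]
Put $\omega(j)=(1+j_+)\min(1+j_+,e^{j/2})$, and sum over the unit intervals below $m_n$. On $E'$ we get
\[
I_n\le Ce^{3d/2}(1+\Sigma),\qquad \Sigma:=\ell^3\1_{\{m_n\ge z_0\}}+\sum_{j\in\mathbb Z,\,j\le\ell}\omega(j)\,\Xi(j),
\]
and
\begin{equation}\label{Sigma}
\E[\Sigma;E']\le C\ell^5\big(\E[Y_{n-\tau}\wedge1]+L^{-\delta}\big).
\end{equation}
Since $e^{d_L}=L^{o(1)}$, it follows that $\E I_n\le L^{o(1)}$ for $n\ge\tau$. Together with \eqref{basic}, \eqref{gain} and $T\ge cL\tau$, this proves (i).

Now let $n\ge2\tau$. If $d>y$, then $F_n(a)\ge1/2$ for $a\ge B_{n-\tau}-y+C$. Apply (i) from generation $n-\tau$ with $s=0$, and integrate over a unit interval. This gives
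\[
\P(d>y)\le Ce^{-3y}+CL^{-1/2}.
\]
So $d$ is tight, and Lemma \ref{count}(i) shows that $R(L)Y_n$ is tight. The same bound gives $\E[e^{2d};E']\le C$. Finally, $e^{3d_L/2}\E[\Sigma;E']\to0$ by \eqref{Ysmall} and \eqref{Sigma}. This proves (ii).
\end{proof}

\section{Convergence of the drift of $F_n^s$}

Let $\cX_n^i$ be the set of particles of colour $i$ in $\cX_n$, and define the probability vector $p_n$ by
\[
p_n^i:=\sum_{u\in\cX_n^i}q(H(u)-B_n)\Big/\sum_{u\in\cX_n}q(H(u)-B_n).
\]
We call a generation $n=n(N)$ \emph{late} if $(n-n_0)/\tau\to\infty$. With a single colour we take $n_0=0$. The results of this section hold along all sequences of generations, colourings and initial configurations that meet their hypotheses, so they hold uniformly. The main one is Proposition \ref{drift}. Its proof uses Lemmas \ref{gumbel} and \ref{edge}, which come after it.

\begin{proposition}\label{drift}
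Let
\[
\Delta(a;p,s):=\exp\Big(-\sum_ip^ie^{s_i-a}\Big)\sum_ip^ie^{s_i-a}(b+s_i-a).
\]
If $n$ is late, then
\[
\E\int\Big|T\big(\E[F^s_{n+1}(B_n+a)\mid\cF_n]-F_n^s(B_n+a)\big)-\Delta(a;p_n,s)\Big|\,da\to0 .
\]
\end{proposition}

\begin{proof}
Measure heights from $B_n+b$. By Lemmas \ref{gumbel} and \ref{edge}, the counting measure of $\cX_n^i$, divided by $N$, is asymptotically $p_n^ic_*^{-1}R(y)e^{-y}dy$ on $y>0$. The counting measure of the particles of colour $i$ removed in generation $n+1$ is given by the same formula on $y<0$.

Put $t_i=b+s_i-a$, and recall that $NTq(0)=c_*e^{-b}$. By \eqref{q3} and Lemma \ref{WH},
\begin{align*}
T\sum_{v\in\cC_{n+1}\setminus\cX_{n+1}}q(H^s(v)-B_n-a)&=\sum_ip_n^ie^{s_i-a}\int_{-(t_i)_+}^0R(y)K(y+t_i)\,dy+o(1)\\
&=\sum_ip_n^ie^{s_i-a}(t_i)_++o(1),\\
T\sum_{u\in\cX_n:\,H^s(u)<B_n+a}\bar q(H^s(u)-B_n-a)&=\sum_ip_n^ie^{s_i-a}\int_0^{(-t_i)_+}R(y)K(y+t_i)\,dy+o(1)\\
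&=\sum_ip_n^ie^{s_i-a}(-t_i)_++o(1),
\end{align*}
in probability, locally uniformly in $a$. The two sums over particles are of order $1/T$, so the products in $\cL_{n+1}$ and $\cG_n$ can be linearised. By Lemma \ref{gumbel}, both $F_n^s(B_n+a)$ and $F_{n+1}^s(B_n+a)$ equal the exponential factor of $\Delta$ up to $o(1)$. Hence
\[
T(\cL_{n+1}-\cG_n)(B_n+a)-\Delta(a;p_n,s)\to0
\]
in probability, locally uniformly in $a$.

It remains to control large $|a|$. For $\cL_{n+1}$, the weight in $I_{n+1}$ handles $a\to-\infty$, and $\cL_{n+1}$ vanishes above $m_{n+1}+|s|=B_n+b+|s|+o(1)$. For $\cG_n$, use \eqref{gain}, Lemma \ref{tails} and the tightness of the normalised counting measure of $\cX_n$. So the convergence holds in $L^1(da)$, in probability. Proposition \ref{apriori}(ii) and \eqref{gain} give uniform integrability, and \eqref{basic} completes the proof.
\end{proof}

\begin{lemma}\label{gumbel}
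Let $n\ge\max(2\tau,n_0)$. In probability, locally uniformly in $a$,
\begin{align}
&\max_{u\in\cX_n}q(H(u)-B_n-a)\to0,\qquad \sum_{u\in\cX_n^i}q(H(u)-B_n-a)=p_n^ie^{-a}+o(1),\label{g1}\\
&F_n^s(B_n+a)=\exp\Big(-\sum_ip_n^ie^{s_i-a}\Big)+o(1),\qquad B_n^s=B_n+\log\sum_ip_n^ie^{s_i}+o(1).\label{g2}
\end{align}
For fixed $A$, the errors tend to $0$ uniformly on $\{R(L)Y_n\le A\}$. Moreover, if $k=O(\tau)$, then $B_{n+k}-B_n\to0$ and $p_{n+k}-p_n\to0$ in probability.
\end{lemma}

\begin{proof}
By Proposition \ref{apriori}(ii) we may assume that $R(L)Y_n\le A$. Then $H(u)-B_n-L\le\log Y_n\to-\infty$, which gives the first claim by \eqref{q1}. By \eqref{q2},
\[
q(x-a)=e^{-a}q(x)+o(e^{x-L}R(L))
\]
uniformly in $x$. Hence, with $z=\sum_{u\in\cX_n}q(H(u)-B_n)$,
\[
F_n(B_n+a)=\exp(-ze^{-a})+o(1).
\]
The tail bounds of Lemma \ref{tails} show that $z\asymp1$ and that the means of the two distributions differ by $o(1)$. These means are $\gamma$ and $\gamma+\log z$. So $z\to1$, and \eqref{g1} and \eqref{g2} follow.

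For the last claim, let $D=B_{n+k}^s-B_n^s$. Apply Proposition \ref{apriori}(i), and \eqref{g2} in generations $n$ and $n+k$. This gives $\E\exp(-e^{-a}e^D)\to\exp(-e^{-a})$ in $L^1_{\rm loc}(da)$, and hence for every $a$ by monotonicity. Therefore $D\to0$ in probability. Taking $s=0$ gives the claim for $B$. Taking the coordinate vectors for $s$ then gives the claim for $p$.
\end{proof}

Let $\cN_n^i(z)$ count the particles of colour $i$ in $\cC_n$ with height at least $z$, and put
\[
U(z):=c_*^{-1}\int_z^\infty R(y)e^{-y}dy,\qquad z\in\R .
\]
The function $U$ is locally Lipschitz and strictly decreasing near $0$, and $U(0)=1$.

\begin{lemma}\label{edge}
If $n$ is late, then for every $z\in\R$ and every colour $i$,
\[
N^{-1}\cN_n^i(B_n+b+z)-p_n^iU(z)\to0\qquad\text{in probability}.
\]
Consequently $m_n-B_n-b\to0$ and $N^{-1}\#\cX_n^i-p_n^i\to0$ in probability.
\end{lemma}

\begin{proof}
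The consequences follow from the first statement, because $U(0)=1$ and selection keeps the $N$ highest particles.

Fix $z$ and a small $\eta>0$. Choose $A$ such that $\P(R(L)Y_k>A)\le\eta$ for all $k\ge2\tau$ and large $N$. Call generation $k$ \emph{good} if $R(L)Y_k\le A$. Let $M$ be a large integer. We write $o_M(1)$ for a quantity that vanishes as $N\to\infty$ and then $M\to\infty$. Renumber the generations so that $n=4M\tau$, and translate so that $B_0=0$. Since $n$ is late, Proposition \ref{apriori} and Lemma \ref{gumbel} apply to all generations from the new origin on.

\smallskip
\noindent\emph{Step 1: mean values for a fixed barrier.} Suppose that generation $k_0$ is good and $B_{k_0}=o(1)$. Let $b'$ be bounded, let $z'$ be fixed, and let $M\tau\le k\le4M\tau$. Consider, without selection, the descendants of $\cX_{k_0}^i$ in generation $k_0+k$. Let $Z_k^i(b',z')$ count those with height at least $b'+z'$ whose ancestors in the intermediate generations lie in $[b',L]$.

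Apply \eqref{m21}, and split the path $\tau$ steps before its end. For the first part use Lemma \ref{limits}(i), \eqref{jen} and $\eps\tau\to\lambda$. For the last part use Lemma \ref{limits}(iii), with Lemma \ref{upper}(i) for domination. We obtain
\[
\E[Z_k^i(b',z')\mid\cF_{k_0}]=\frac{c_*e^{-b'}}{LR(L)}\sum_{u\in\cX_{k_0}^i}e^{H(u)}\big(\hat\kappa\,U(z')\,\varphi(H(u)/L)+o_M(1)\big).
\]
By \eqref{q2} and \eqref{g1},
\[
\sum_{u\in\cX^i_{k_0}}e^{H(u)}\varphi(H(u)/L)=\frac{e^L}{R(L)}(p_{k_0}^i+o(1)).
\]
By \eqref{q3} and \eqref{Tb}, $c_*\hat\kappa e^L/(LR(L)^2)\sim Ne^b$. Since $k_0$ is good, it follows that
\begin{equation}\label{mean}
\E[Z_k^i(b',z')\mid\cF_{k_0}]=N\big(e^{b-b'}p_{k_0}^iU(z')+o_M(1)\big),
\end{equation}
uniformly in $k$.

The limits in Lemma \ref{limits} do not change if the upper barrier is lowered to $L-\ell$ throughout, or if the lower barrier is raised to $\ell$ before the last $\tau$ steps. So \eqref{mean} also holds under these stronger constraints, and hence under any constraints between the two. We may also require both endpoints to be at most $L-\ell$, because $\varphi(1)=0$ and $U(\infty)=0$.

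\smallskip
\noindent\emph{Step 2: a lower bound that is uniform in time.} We claim the following for any $z'\in\R$ and $\eta'>0$. If $M$ is large and generation $0$ is good, then with conditional probability $1-o(1)$,
\begin{equation}\label{low}
\cN_k(b+z')\ge N(U(z')-\eta')\qquad\text{for all }2M\tau\le k\le4M\tau .
\end{equation}

Take $\beta>0$ so small that $e^{-\beta}U(z'-\beta)>U(z')-\eta'/2$. Start an auxiliary branching random walk from the particles of $\cX_0$ with height at most $L-\ell$. Kill it outside $[\ell,L-\ell]$ in generations $1,\dots,M\tau$, and outside $[b+\beta,L-\ell]$ afterwards. In the first period its mean size is at most $C_Me^{L-\ell}=o(N)$. In the second period it is at most $N(e^{-\beta}+o_M(1))$, by \eqref{mean}. For $k\ge2M\tau$, the mean number of children it produces in $[b+z',L-\ell]$ in generation $k$ is $N(e^{-\beta}U(z'-\beta)+o_M(1))$, by Step 1.

By Lemma \ref{var}, each of these counts has variance at most $N^2e^{-\ell/2}$. So with probability $1-o(1)$ they are all within $o(N)$ of their means, for every $k\le4M\tau$. In particular the auxiliary population never exceeds $N$.

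Now use the monotone coupling of \cite{BG}. In each generation, rank both populations by decreasing height, and give particles of equal rank the same displacements for their children. By induction, as long as the auxiliary population has at most $N$ members, each of its particles is no higher than the particle of the same rank in the $N$-branching random walk. The same then holds for the children. This proves \eqref{low}.

Since $U(-\eta)>1$, we may apply \eqref{low} with $z'=-\eta$ and a small $\eta'$. With conditional probability $1-o(1)$, this gives
\begin{equation}\label{mlow}
m_k\ge b-\eta\qquad\text{for all }2M\tau\le k\le4M\tau .
\end{equation}

\smallskip
\noindent\emph{Step 3: the colours.} We return to the original probability space. Take $k_0=2M\tau$, and put $Z^i=Z^i_{2M\tau}(b-\eta,z+\eta)$ and $Z=\sum_iZ^i$. Let $E_0\in\cF_{k_0}$ be the event that $k_0$ is good and $|B_{k_0}|\le\eta_N$. By Lemma \ref{gumbel} we can choose $\eta_N\to0$ so that $\P(E_0^c)\le\eta+o(1)$. Bars will denote conditional means given $\cF_{k_0}$. By \eqref{mean}, for large $M$,
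\[
\bar Z^i=N\big(p_{k_0}^iU(z)+O(\eta)\big)\qquad\text{on }E_0 .
\]

On $E_0$, Doob's inequality for the additive martingale shows that a descendant of $\cX_{k_0}$ exceeds $L$ by generation $n$ with conditional probability at most $C_MY_{k_0}=o(1)$. Combining this with \eqref{low} and \eqref{mlow}, we have, outside an event of probability $3\eta$,
\begin{equation}\label{squeeze}
\cN_n^i(b+z)\le Z^i\ \text{ for all }i,\qquad \sum_i\cN_n^i(b+z)\ge N(U(z)-\eta).
\end{equation}
Hence
\[
\E[|Z-\bar Z|;E_0]=2\,\E[(\bar Z-Z)_+;E_0]\le C\eta N,
\]
with $C$ independent of $\eta$ and $M$. Given $\cF_{k_0}$ the $Z^i$ are independent. Jensen's inequality therefore gives $\E[|Z^i-\bar Z^i|;E_0]\le C\eta N$ for each $i$.

Returning to \eqref{squeeze}, we find that $N^{-1}\cN_n^i(b+z)=p_{k_0}^iU(z)+O(\sqrt\eta)$ with probability $1-O(\sqrt\eta)$. By Lemma \ref{gumbel}, $B_n\to0$ and $p_n-p_{k_0}\to0$ in probability. Using the estimate at two points close to $z$, on either side of it, and letting $\eta\to0$ completes the proof.
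\end{proof}

\section{Proof of Theorem \ref{T1}}

Take one colour and $s=0$. We have $B_{n+1}-B_n=-\int(F_{n+1}-F_n)(a)\,da$ and
\[
\int\Delta(a;1,0)\,da=\int(b-a)e^{-a-e^{-a}}da=b-\gamma .
\]
So Proposition \ref{drift} gives $\E[B_{n+1}-B_n]=(\gamma-b+o(1))/T$, uniformly in $n\ge T$. For fixed $N$, Lemma \ref{tails}(ii) shows that $\E B_n/n\to\eps-v_N$. Hence, for every admissible slope,
\begin{equation}\label{vN}
v_N=\eps+\frac{b-\gamma+o(1)}{T}=\eps+\frac1T\Big(\log\frac{c_*e^{-\gamma}}{NTq_\eps(0)}+o(1)\Big).
\end{equation}
Here $T\sim T(\log N)$. Taking $\eps=\eps_*(\Lambda_N)$ gives $v_N=\eps_*(\Lambda_N)+O(1/T)$. In particular $v_N\sim\lambda/\tau(\log N)\sim\eps_*(\log N)$, by \eqref{cut} and \eqref{scales}.

Next we identify $T$. The same slope is admissible for $N$ and for any $N'\in[N,2N]$. So \eqref{vN} gives
\begin{equation}\label{incr}
v_N-v_{N'}=\frac{\log(N'/N)+o(1)}{T(\log N)} .
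\end{equation}
Sum this along $N,2N,4N,\dots$. Since $T(\cdot)$ is regularly varying of index $1+\alpha$, Karamata's theorem yields
\[
v_N\sim\int_{\log N}^\infty\frac{dx}{T(x)}\sim\frac{\log N}{\alpha\,T(\log N)} .
\]
Thus $T\sim T_N$, and the first two assertions of the theorem are proved.

For \eqref{speed1}, let $N'=\lfloor N/(R(\log N)^2\log N)\rfloor$. Then $\Lambda_{N'}=\log N+o(1)$, so \eqref{vN} gives $v_{N'}=\eps_*(\log N)+O(1/T_N)$. Summing \eqref{incr} between $N'$ and $N$, we get
\[
v_{N'}-v_N\sim\frac{\log(N/N')}{T_N}\sim(1+2\alpha\rho)\log\log N\cdot\frac{\alpha\,\eps_*(\log N)}{\log N},
\]
which is \eqref{speed1}.

Finally, let $\eps_\pm=\eps_*(\Lambda_N\pm h)$ for a constant $h$. For these slopes $b=\pm h+O(1)$, where the bound on the error does not depend on $h$. For large $h$, \eqref{vN} therefore gives $\eps_+<v_N<\eps_-$. Since $L(\cdot)$ is monotone, the slope $v_N$ is itself admissible. Taking $\eps=v_N$ in \eqref{vN} shows that $b\to\gamma$, which is \eqref{speed2}. \qed

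\section{Proof of Theorem \ref{T2}}

Take $\eps=v_N$. Then $b\to\gamma$, and the two definitions of $m_n$ agree. Every generation $n\ge n_N$ is late, since $v_N\asymp1/\tau$. Fix $\theta\in\R$ and put $\chi_n=\int e^{\mathrm i\theta a}dF_n(a)$. By Lemma \ref{gumbel},
\begin{equation}\label{chi}
\chi_n=e^{\mathrm i\theta B_n}\Gamma(1-\mathrm i\theta)+o(1).
\end{equation}
Here and below the errors tend to $0$ in $L^1$, uniformly in $n\ge n_N$. Integration by parts and Proposition \ref{drift} give
\begin{align*}
T\,\E[\chi_{n+1}-\chi_n\mid\cF_n]&=-\mathrm i\theta e^{\mathrm i\theta B_n}\int e^{\mathrm i\theta a}(\gamma-a)e^{-a-e^{-a}}da+o(1)\\
&=-\mathrm i\theta e^{\mathrm i\theta B_n}\big(\gamma\Gamma(1-\mathrm i\theta)+\Gamma'(1-\mathrm i\theta)\big)+o(1)=\Psi(\theta)\chi_n+o(1).
\end{align*}
Iterating, we get $\E[\chi_{n+k}\mid\cF_n]=e^{t\Psi(\theta)}\chi_n+o(1)$ whenever $k/T\to t$. Since $\Gamma(1-\mathrm i\theta)\ne0$, \eqref{chi} turns this into
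\[
\E\big[e^{\mathrm i\theta(B_{n+k}-B_n)}\mid\cF_n\big]\to e^{t\Psi(\theta)}\qquad\text{in }L^1 .
\]
Successive conditioning gives the joint convergence of the increments of $B$ to those of $\xi$. By Lemma \ref{edge}, we may replace $B_n$ by $m_n-b$ at the finitely many times involved. The cumulants are read from the expansion $\Psi(\theta)=\sum_{k\ge2}\zeta(k)(\mathrm i\theta)^k$, valid for $|\theta|<1$. \qed

\section{Proof of Theorem \ref{T3}}

Let $\Pi$ be the Bolthausen--Sznitman coalescent on the positive integers. We use two standard facts \cite{BS,Pi}. First, $\Pi(t+t')$ is obtained by merging the blocks of $\Pi(t)$ according to an independent copy of $\Pi(t')$. Second, for $t>0$, $\Pi(t)$ is an exchangeable partition whose frequencies are the normalised jumps, during a unit of time, of a stable subordinator of index $e^{-t}$.

Give the blocks of $\Pi(t)$ independent colours with law $p$, and let $\mathcal B_t(p,\cdot)$ be the law of the resulting colour frequencies. These frequencies are $\sigma_i/\sum_j\sigma_j$, where the $\sigma_i$ are independent and $\E e^{-x\sigma_i}=\exp(-p^ix^{e^{-t}})$. In particular $\mathcal B_t(p,\cdot)$ is weakly continuous in $p$. Put
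\[
\Phi(p,s):=\log\sum_ip^ie^{s_i}.
\]
By scaling, $\sum_ie^{s_i}\sigma_i$ has the law of $\exp\{e^t\Phi(p,e^{-t}s)\}\sum_i\sigma_i$. Hence
\begin{equation}\label{PD}
\int\Phi(p',s)\,\mathcal B_t(p,dp')=e^t\,\Phi(p,e^{-t}s).
\end{equation}

\begin{lemma}\label{flow}
Let the colours be assigned in generation $n_0\ge2\tau$, and let $(n-n_0)/T\to t>0$. For every continuous function $f$ on the simplex,
\[
\E[f(p_n)\mid\cF_{n_0}]-\mathcal B_tf(p_{n_0})\to0\qquad\text{in }L^1 .
\]
\end{lemma}

\begin{proof}
A direct computation gives
\[
\int\Delta(a;p,s)\,da=b-\gamma+s\cdot\nabla_s\Phi(p,s)-\Phi(p,s).
\]
Let $D_k=B_k^s-B_k$. Then $|D_k|\le|s|$, and $D_k=\Phi(p_k,s)+o(1)$ by \eqref{g2}. By Proposition \ref{drift},
\[
T\,\E[D_{k+1}-D_k\mid\cF_k]=\Phi(p_k,s)-s\cdot\nabla_s\Phi(p_k,s)+o(1)
\]
in $L^1$, uniformly in $k\ge n_0+\sqrt{\tau T}$. For the $o(T)$ earlier generations $k\ge n_0$, the left side is bounded in $L^1$, by \eqref{basic}, \eqref{gain} and Proposition \ref{apriori}(ii).

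Let $\Upsilon=\Upsilon_N$ be $\cF_{n_0}$-measurable with $|\Upsilon|\le1$. Set $h_N(t,s)=\E[\Upsilon\,\Phi(p_{n_0+\lfloor tT\rfloor},s)]$. We have shown that, locally uniformly in $t$,
\[
h_N(t,s)=h_N(0,s)+\int_0^t\big(h_N-s\cdot\nabla_sh_N\big)(t',s)\,dt'+o(1).
\]
The first two derivatives of $h_N$ in $s$ are uniformly bounded. So every subsequence has a further subsequence along which $h_N$ and $\nabla_sh_N$ converge locally uniformly. The limit solves $\partial_th+s\cdot\nabla_sh=h$, and therefore $h(t,s)=e^th(0,e^{-t}s)$. Since $\Upsilon$ is arbitrary, comparison with \eqref{PD} proves the lemma for $f=\Phi(\cdot,s)$.

These functions span a dense subspace of the continuous functions on the simplex. Indeed, they include the constants and the functions $\log(1+\sum_ip^iy_i)$ for small $y$. The derivatives of the latter at $y=0$ are nonzero multiples of all the monomials in $p$.
\end{proof}

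\noindent\emph{Proof of Theorem \ref{T3}.} Fix $0<t_1<\dots<t_j$ and an integer $r$. In each of the generations $n_N-\lfloor t_iT_N\rfloor$, give every particle an independent uniform label in $\{1,\dots,r\}$. The colour of a particle is the list of labels received so far along its line of descent.

By \eqref{g1}, no single particle carries a non-vanishing share of the weights that define $p_n$. So each labelling splits every coordinate of $p_n$ into $r$ asymptotically equal parts. Between labellings, Lemma \ref{flow} applies. Hence $p_{n_N}$ converges in law to the vector obtained by alternately splitting and applying the kernels
\[
\mathcal B_{t_j-t_{j-1}},\ \dots,\ \mathcal B_{t_2-t_1},\ \mathcal B_{t_1}.
\]
By Lemma \ref{edge}, the colours of the $k$ sampled particles are asymptotically i.i.d.\ with law $p_{n_N}$, given this vector.

Now give independent uniform labels to the blocks of $\Pi(t_1),\dots,\Pi(t_j)$, and colour each integer by the labels of the blocks that contain it. By the merging property of $\Pi$ and the definition of $\mathcal B$, the colours of $1,\dots,k$ have exactly the limit law just described.

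In both models, the partition by the $i$-th label is the ancestral partition at time $t_i$, unless two distinct ancestors received the same label. The probability that this happens for some $i$ is at most $jk^2/r$. Letting $N\to\infty$ and then $r\to\infty$ proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{AS} A\"id\'ekon, E. and Shi, Z. (2014). The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} {\bf 42}, 959--993.

\bibitem{BG} B\'erard, J. and Gou\'er\'e, J.-B. (2010). Brunet--Derrida behavior of branching-selection particle systems on the line. \emph{Comm. Math. Phys.} {\bf 298}, 323--342.

\bibitem{BBS} Berestycki, J., Berestycki, N. and Schweinsberg, J. (2013). The genealogy of branching Brownian motion with absorption. \emph{Ann. Probab.} {\bf 41}, 527--618.

\bibitem{BeD} Bertoin, J. and Doney, R. A. (1994). On conditioning a random walk to stay nonnegative. \emph{Ann. Probab.} {\bf 22}, 2152--2167.

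\bibitem{Bi} Biggins, J. D. (1998). Lindley-type equations in the branching random walk. \emph{Stochastic Process. Appl.} {\bf 75}, 105--133.

\bibitem{BK} Biggins, J. D. and Kyprianou, A. E. (2005). Fixed points of the smoothing transform: the boundary case. \emph{Electron. J. Probab.} {\bf 10}, 609--631.

\bibitem{BS} Bolthausen, E. and Sznitman, A.-S. (1998). On Ruelle's probability cascades and an abstract cavity method. \emph{Comm. Math. Phys.} {\bf 197}, 247--276.

\bibitem{BM} Boutaud, P. and Maillard, P. (2020). Seneta--Heyde norming for branching random walks with $\alpha$-stable spine. arXiv:2004.03393.

\bibitem{BD} Brunet, \'E. and Derrida, B. (1997). Shift in the velocity of a front due to a cutoff. \emph{Phys. Rev. E} {\bf 56}, 2597--2604.

\bibitem{BDMM1} Brunet, \'E., Derrida, B., Mueller, A. H. and Munier, S. (2006). Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts. \emph{Phys. Rev. E} {\bf 73}, 056126.

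\bibitem{BDMM2} Brunet, \'E., Derrida, B., Mueller, A. H. and Munier, S. (2007). Effect of selection on ancestry: an exactly soluble case and its phenomenological generalization. \emph{Phys. Rev. E} {\bf 76}, 041104.

\bibitem{CC} Caravenna, F. and Chaumont, L. (2008). Invariance principles for random walks conditioned to stay positive. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 44}, 170--190.

\bibitem{CM} Cortines, A. and Mallein, B. (2017). A $N$-branching random walk with random selection. \emph{ALEA} {\bf 14}, 117--137.

\bibitem{DS} Derrida, B. and Simon, D. (2007). The survival probability of a branching random walk in presence of an absorbing wall. \emph{Europhys. Lett.} {\bf 78}, 60006.

\bibitem{DR} Durrett, R. and Remenik, D. (2011). Brunet--Derrida particle systems, free boundary problems and Wiener--Hopf equations. \emph{Ann. Probab.} {\bf 39}, 2043--2078.

\bibitem{Fe} Feller, W. (1971). \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed. Wiley, New York.

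\bibitem{GHS} Gantert, N., Hu, Y. and Shi, Z. (2011). Asymptotics for the survival probability in a killed branching random walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 47}, 111--129.

\bibitem{Ha} Hallatschek, O. (2011). The noisy edge of traveling waves. \emph{Proc. Natl. Acad. Sci. USA} {\bf 108}, 1783--1787.

\bibitem{HLZ} He, H., Liu, J. and Zhang, M. (2018). On Seneta--Heyde scaling for a stable branching random walk. \emph{Adv. in Appl. Probab.} {\bf 50}, 565--599.

\bibitem{IL} Ibragimov, I. A. and Linnik, Yu. V. (1971). \emph{Independent and Stationary Sequences of Random Variables}. Wolters-Noordhoff, Groningen.

\bibitem{LZ} Liu, J. and Zhang, M. (2018). A note on the critical barrier for the survival of $\alpha$-stable branching random walk with absorption. arXiv:1808.03407.

\bibitem{Mai} Maillard, P. (2016). Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. \emph{Probab. Theory Related Fields} {\bf 166}, 1061--1173.

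\bibitem{Mal} Mallein, B. (2018). $N$-branching random walk with $\alpha$-stable spine. \emph{Theory Probab. Appl.} {\bf 62}, 295--318. arXiv:1503.03762.

\bibitem{PRT} Penington, S., Roberts, M. I. and Talyig\'as, Z. (2022). Genealogy and spatial distribution of the $N$-particle branching random walk with polynomial tails. \emph{Electron. J. Probab.} {\bf 27}, no. 93.

\bibitem{Pi} Pitman, J. (1999). Coalescents with multiple collisions. \emph{Ann. Probab.} {\bf 27}, 1870--1902.

\bibitem{Sch} Schaefer, H. H. (1974). \emph{Banach Lattices and Positive Operators}. Springer, Berlin.

\end{thebibliography}

\end{document}
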